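\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumitem,hyperref}
\usepackage[a4paper,total={16cm,23cm}]{geometry}
\setlist[enumerate,1]{label={\textup{(\roman*)}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}

\begin{document}

\title[On the absolute retract problem]{On the absolute retract problem in rearrangement-invariant quasi-Banach function spaces}
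\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two results on the topology of classical quasi-Banach function spaces. The first is that weak $L^1$, and with it every $L^p$ for $0\le p<1$, contains a compact convex set that is not an absolute retract. This answers the absolute retract problem for compact convex sets in the negative. Among Lorentz spaces and regular weak Marcinkiewicz spaces, such a set exists exactly when local integrability fails. The second is that $\ell^p$, $0<p<1$, has a closed subspace that is not an absolute retract. Thus a separable infinite-dimensional quasi-Banach space need not be homeomorphic to Hilbert space.
\end{abstract}

\maketitle

\section{Introduction}

Quasi-Banach function spaces enter analysis through endpoint estimates, the standard example being weak $L^1$. Much recent work asks which parts of the Banach theory remain available for them, see \cite{LN}, \cite{MNPT}, and \cite{NP}. In \cite{MNPT}, Musilov\'a, Nekvinda, Pe\v sa and Tur\v cinov\'a proved the Luxemburg representation theorem for rearrangement-invariant quasi-Banach function spaces and studied the weak Marcinkiewicz space $m_\varphi$, the largest such space with a given fundamental function. In particular, they determined when $m_\varphi$ satisfies the local integrability axiom (P5), without which the associate space is trivial.

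The present paper asks the same question about the basic tools of nonlinear analysis. Dugundji's theorem \cite{Dug} says that every convex subset of a Banach space is an absolute retract, so that continuous maps into it can be extended. By Keller's theorem \cite{Kel}, every infinite-dimensional compact convex subset of a Banach space is homeomorphic to the Hilbert cube. By Kadec's theorem \cite{Kad}, every separable infinite-dimensional Banach space is homeomorphic to $\ell^2$. Dobrowolski and Toru\'nczyk \cite{DT} showed that the last two conclusions hold in a complete metric linear space exactly when the set in question is an absolute retract. Everything therefore depends on whether Dugundji's theorem needs local convexity. This question is known as the absolute retract problem, see \cite{BP} and \cite{West}.

Cauty \cite{Cau} constructed a metric linear space that is not an absolute retract, and his example was refined by Dobrowolski and Kalton \cite{DK}. Two cases were not covered. One is the case of compact convex sets, which is recorded as an open problem in \cite{West} and, after Cauty's work, in \cite{BCZ}. The natural candidates for a counterexample were Roberts's compact convex sets without extreme points \cite{Rob}, but these turned out to be absolute retracts, see \cite{NSA} and \cite{NT}. The other is the case of quasi-Banach spaces. Cauty obtains his topology by an infinite induction that gives no control of how neighbourhoods scale. To the best of our knowledge, both cases have remained open. We settle both of them inside classical spaces.

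Compact convex sets are the subject of Section~\ref{S:compact}. Theorem~\ref{T:compact} produces a compact convex set that is not an absolute retract in weak $L^1$ and in many other rearrangement-invariant spaces. The set is not homeomorphic to the Hilbert cube, and it is not admissible in the sense of Klee \cite{Klee}, so the approximation by finite-dimensional maps on which Leray--Schauder theory rests is not available in it. For Lorentz spaces and for regular weak Marcinkiewicz spaces, the existence of such a set is equivalent to the failure of (P5), see Corollaries~\ref{C:marc} and~\ref{C:lorentz}.

Linear spaces are treated in Section~\ref{S:linear}. Theorem~\ref{T:linear} gives, for every $p\in(0,1)$, a closed subspace of $\ell^p$ that is not an absolute retract. Consequently, Kadec's theorem and the Bartle--Graves theorem on continuous sections both fail for quasi-Banach spaces.

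The two results rest on a covering theorem, proved in Section~\ref{S:cover}, for Dranishnikov's infinite-dimensional cell-like image of a sphere. The idea of using this compactum is Cauty's. The new point is an order of quantifiers: the number of clusters allowed at each scale may be prescribed \emph{before} the scales are chosen. This is what lets us work with a quasinorm given in advance. The probabilistic Lemma~\ref{L:needle} is a version of Roberts's needle points (see \cite{KPR}) that depends continuously on a parameter, with bounds independent of the dimension of the parameter space. We obtain compactness by multiplying infinitely many such needles together. Lemma~\ref{L:partition} is a simple form of the random partitions used in the theory of metric embeddings, see e.g.~\cite{LeeNaor}.

\section{Preliminaries}

This section fixes the notation and collects the known results that we use. All balls $B(x,r)$ are closed, and $\Lip f$ is the Lipschitz constant of $f$. The \emph{multiplicity} of a family of sets is the largest number of its members that have a common point. A subset of a metric space is \emph{$(m,\delta)$-small} if it is the union of at most $m$ sets of diameter at most $\delta$.

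\subsection{Quasi-Banach function spaces}
Our terminology is that of \cite{MNPT}. Let $(\mathcal R,\mu)$ be a non-atomic $\sigma$-finite measure space with $\mu(\mathcal R)>0$. A quasi-Banach function norm is a quasinorm on measurable functions that has the lattice and Fatou properties and is finite on characteristic functions of sets of finite measure. The corresponding space $X$ is complete. It is rearrangement-invariant (r.i.) if $\norm f_X$ depends only on the non-increasing rearrangement $f^*$. It satisfies (P5) if for each set $E$ of finite measure there is a constant $C_E$ such that $\int_E\abs f\,d\mu\le C_E\norm f_X$ for all $f$.

\begin{theorem}[{\cite[Theorem~3.1]{MNPT}}]\label{T:rep}
For every r.i.\ quasi-Banach function space $X$ over $(\mathcal R,\mu)$ there is a unique r.i.\ quasi-Banach function space $\overline X$ over $[0,\mu(\mathcal R))$ such that $\norm f_X=\norm{f^*}_{\overline X}$ for all $f$.
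\end{theorem}

A function $\varphi\colon[0,\infty)\to[0,\infty)$ is \emph{admissible} if it is non-decreasing and left-continuous, vanishes only at zero, and satisfies $\varphi(2t)\le C_\varphi\varphi(t)$ for some constant $C_\varphi$. The weak Marcinkiewicz space $m_\varphi$ is given by the quasinorm $\sup_t\varphi(t)f^*(t)$.

\begin{theorem}[{\cite[Proposition~4.3, Theorem~4.12, Section~4.2]{MNPT}}]\label{T:marc}
If $\varphi$ is admissible, then $m_\varphi$ is an r.i.\ quasi-Banach function space. It satisfies \textup{(P5)} if and only if $\int_0^1dt/\varphi(t)<\infty$.
\end{theorem}

\begin{definition}
An admissible function $\varphi$ is \emph{regular} if $\frac32\varphi(t)\le\varphi(2t)\le2\varphi(t)$ for all $t\in(0,\frac12]$.
\end{definition}

\begin{example}\label{E:phi}
The function $\varphi(t)=t$, for which $m_\varphi$ is weak $L^1$, is regular. So is the function equal to $t\log_2(8/t)$ on $(0,1]$ and to $3t$ elsewhere. In both cases $\int_0^1dt/\varphi(t)=\infty$.
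\end{example}

\subsection{Cell-like maps}
The following theorem is the only deep result that we need. It combines Dranishnikov's example \cite{Dra} with a theorem of Edwards and Walsh \cite{Wal}, which together give $n=7$. Dydak and Walsh \cite{DW} later obtained $n=5$.

\begin{theorem}\label{T:dra}
There are an integer $n$, a compact metric space $(K,d)$ of infinite covering dimension, and a continuous surjection $\pi\colon S^n\to K$ that is cell-like. That is, every neighbourhood $U$ of a fibre of $\pi$ contains a neighbourhood of that fibre which is contractible in $U$.
\end{theorem}

We fix $n$, $K$ and $\pi$ for the rest of the paper. Since $K$ is infinite-dimensional, for every $M$ there is an $\eps>0$ such that $K$ has no finite closed cover of multiplicity at most $M$ by sets of diameter at most $\eps$; see \cite[Section~1.6]{Eng}. The next lemma is a standard lifting property of cell-like maps (compare \cite{Lac}), and we prove it in the form we need.

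\begin{lemma}\label{L:lift}
For every $M\ge1$ and $\eps>0$ there is an $r>0$ with the following property. Let $P$ be a finite simplicial complex whose vertices are points of $K$, and assume that the vertex set of each simplex has at most $M$ elements and diameter at most $r$. Then there is a continuous $g\colon\abs P\to S^n$ such that $d(\pi g(y),v)\le\eps$ whenever $y$ lies in a simplex with vertex $v$.
\end{lemma}

\begin{proof}
For $M=1$ choose $g(v)\in\pi^{-1}(v)$. Let $M>1$ and proceed by induction. Every neighbourhood of a fibre $\pi^{-1}(z)$ contains the preimage of a neighbourhood of $z$. Hence Theorem~\ref{T:dra} and the Lebesgue number lemma give a $\delta>0$ such that, whenever $A\subseteq K$ has diameter at most $\delta$, the set $\pi^{-1}(A)$ is contractible in the preimage of a set of diameter at most $\eps/2$.

Put $\eps'=\frac14\min\{\delta,\eps\}$ and choose $r\le\eps'$ that works for $M-1$ and $\eps'$. This defines $g$ on all simplices with fewer than $M$ vertices. If $\Delta$ has $M$ vertices, then $\pi g(\partial\Delta)\subseteq B(v,2\eps')$ for each of its vertices $v$. So $g$ extends over $\Delta$ in such a way that $\pi g(\Delta)$ has diameter at most $\eps/2$, and then $\pi g(\Delta)\subseteq B(v,\eps)$.
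\end{proof}

\subsection{Absolute retracts}
A metrisable space $C$ is an \emph{absolute retract} if every continuous map from a closed subset of a metrisable space into $C$ extends continuously to the whole space. Retracts of absolute retracts are absolute retracts. So are all convex subsets of metrisable locally convex spaces \cite{Dug}. A convex subset $C$ of a quasi-Banach space is \emph{Klee admissible} if, for every compact $A\subseteq C$, the inclusion of $A$ is a uniform limit of continuous maps of $A$ into finite-dimensional convex subsets of $C$.

All measures on $K$ in this paper have finite support. For such a measure $\nu$ and a scalar or vector function $f$ on $K$ we write $\nu(f)=\sum_v\nu(\{v\})f(v)$. The unit mass at $x$ is denoted by $e_x$.

\begin{lemma}\label{L:approx}
Let $\Phi$ be a continuous map of $K$ into a quasi-Banach space. Let $\mathcal N$ be either the set of all probability measures or the set of all scalar measures on $K$, and let $C$ be the closure of $\{\nu(\Phi);\ \nu\in\mathcal N\}$. Assume that $C$ is an absolute retract or is Klee admissible. Then for every $\theta>0$ there are a finite set $V\subseteq K$ and measures $\nu_x\in\mathcal N$, supported in $V$ and depending continuously on $x\in K$, such that
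\[
\norm{\nu_x(\Phi)-\Phi(x)}\le\theta\qquad\text{for all }x\in K.
\]
\end{lemma}

\begin{proof}
Regard $K$ as a subset of the Hilbert cube $Q$. Under either assumption there is a continuous $\Psi\colon Q\to C$ that is as close to $\Phi$ on $K$ as we wish. In the second case this is because finite-dimensional convex sets are absolute retracts. Let $p_N$ be the projection of $Q$ onto $[0,1]^N\subseteq Q$. By uniform continuity we may fix $N$ so that $\Psi\circ p_N$ is as close to $\Psi$ as we wish.

Triangulate $[0,1]^N$ and let $\lambda_y$ be the barycentric coordinate of the vertex $y$. Choose $\nu^y\in\mathcal N$ with $\nu^y(\Phi)$ close to $\Psi(y)$, and put $\nu_x=\sum_y\lambda_y(p_Nx)\nu^y$. Then
\[
\nu_x(\Phi)-\Psi(p_Nx)=\sum_y\lambda_y(p_Nx)\bigl(\nu^y(\Phi)-\Psi(p_Nx)\bigr).
\]
This sum has at most $N+1$ non-zero terms, and $N$ is already fixed. It is therefore uniformly small when the triangulation is fine enough and the $\nu^y(\Phi)$ are close enough to $\Psi(y)$.
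\end{proof}

\subsection{Partitions of unity}
A fine partition of unity on $K$ must have large multiplicity. We get around this by using many partitions, most of which take only the values $0$ and $1$ at any given point.

\begin{lemma}\label{L:partition}
For all $r,\eta>0$ there are integers $T,N$, points $z_1,\dots,z_N\in K$, and Lipschitz functions $u_{\tau,i}\colon K\to[0,1]$, $1\le\tau\le T$, $1\le i\le N$, such that
\begin{enumerate}
\item $\sum_iu_{\tau,i}=1$ for every $\tau$,
\item $u_{\tau,i}$ vanishes outside $B(z_i,r)$,
\item for every $x\in K$, at most $\eta T$ of the values $u_{\tau,i}(x)$ lie in $(0,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a Lipschitz partition of unity $\psi_1,\dots,\psi_N$ with $\psi_i$ vanishing outside a ball $B(z_i,r)$, and take $T\ge2N/\eta$. Let $u_{\tau,i}(x)$ be $T$ times the length of
\[
\Bigl[\sum_{l<i}\psi_l(x),\sum_{l\le i}\psi_l(x)\Bigr]\cap\Bigl[\frac{\tau-1}T,\frac\tau T\Bigr].
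\]
The first two properties are clear. For given $x$ and $i$, at most two values of $\tau$ give a number in $(0,1)$.
\end{proof}

\section{Covering theorem}\label{S:cover}

This section contains the topological part of the argument, which is the following theorem.

\begin{theorem}\label{T:cover}
For every sequence $(m_k)_{k\ge1}$ of positive integers there are $\eps>0$ and positive numbers $(\delta_k)_{k\ge1}$ with the following property. There is no closed cover $(A_v)_{v\in V}$ of $K$, indexed by a finite set $V\subseteq K$, such that
\begin{enumerate}
\item $A_v\subseteq B(v,\eps)$ for every $v\in V$, and
\item the set $\{v\in V;\ x\in A_v\}$ is $(m_k,\delta_k)$-small for every $x\in K$ and every $k$.
\end{enumerate}
\end{theorem}

We will lower the multiplicity of such a cover one scale at a time. For a closed set $\Gamma\subseteq K\times K$ write $\Gamma(x)=\{z;\ (x,z)\in\Gamma\}$. We say that $\Gamma$ is \emph{$(M,\eps)$-controlled} if there are a finite family of closed sets $A_i\subseteq K$ of multiplicity at most $M$ and points $z_i\in K$ such that for each $(x,z)\in\Gamma$ there is an $i$ with $x\in A_i$ and $d(z,z_i)\le\eps$. In the next lemma, the important feature is that the new multiplicity does not depend on $M$.

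\begin{lemma}\label{L:compress}
For every $M\ge1$ and $\eps>0$ there are $r,\delta>0$ such that the following holds for every $m\ge1$. If a closed set $\Gamma\subseteq K\times K$ is $(M,r)$-controlled and every $\Gamma(x)$ is $(m,\delta)$-small, then $\Gamma$ is $((n+1)m,\eps)$-controlled.
\end{lemma}

\begin{proof}
We first choose $r$ and $\delta$, without reference to $\Gamma$. Let $r\le\eps/12$ be such that $6r$ has the property of Lemma~\ref{L:lift} for $M$ and $\eps/4$. Fix a finite $r$-net $W$ in $K$. Let $P$ be the complex whose simplices are the subsets of $W$ with at most $M$ elements and diameter at most $6r$, and let $g\colon\abs P\to S^n$ be given by Lemma~\ref{L:lift}.

Let $\Sigma$ be the set of all $(b,z)\in[0,1]^W\times K$ such that $b$ has at most $M$ non-zero coordinates and there is a $w\in W$ with $b_w=1$ and $d(z,w)\le2r$. This set is compact. For $(b,z)\in\Sigma$ the numbers
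\[
b_w\,\bigl(3r-d(z,w)\bigr)^+,\qquad w\in W,
\]
have a positive sum. After normalisation they are the barycentric coordinates of a point of $\abs P$, in a simplex whose vertices lie in $B(z,3r)$. Applying $g$ to this point, we obtain a continuous map $h\colon\Sigma\to S^n$ with
\begin{equation}\label{E:h}
d(\pi h(b,z),z)\le\eps/4+3r\le\eps/2.
\end{equation}

Take a finite cover of $S^n$ by non-empty closed sets $D_i$, of multiplicity at most $n+1$, such that each $\pi(D_i)$ has diameter at most $\eps/2$. Choose $z_i\in\pi(D_i)$. Every point of $S^n$ has a neighbourhood that meets at most $n+1$ of the sets $D_i$. Hence there is a $\gamma>0$ such that every set of diameter at most $\gamma$ meets at most $n+1$ of them. By uniform continuity, choose $\delta>0$ such that $h(b,z)$ and $h(b,z')$ are at distance at most $\gamma$ whenever $(b,z),(b,z')\in\Sigma$ and $d(z,z')\le\delta$.

Now let $\Gamma$ be as in the statement. Move each point of the controlling family to a nearest point of $W$, and unite the sets that receive the same point. This gives closed sets $(A_w)_{w\in W}$ of multiplicity at most $M$ such that for each $(x,z)\in\Gamma$ there is a $w$ with $x\in A_w$ and $d(z,w)\le2r$. By compactness, the $s$-neighbourhoods of these sets still have multiplicity at most $M$ for some $s>0$. Put $b_w(x)=(1-\dist(x,A_w)/s)^+$, with $b_w=0$ if $A_w$ is empty. Then $(b(x),z)\in\Sigma$ for all $(x,z)\in\Gamma$. Define
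\[
A_i'=\{x\in K;\ h(b(x),z)\in D_i\text{ for some }z\in\Gamma(x)\}.
\]
These sets are closed, being projections of compact sets. For each $x$, the image of $\Gamma(x)$ under $h(b(x),\cdot)$ is $(m,\gamma)$-small, so $x$ belongs to at most $(n+1)m$ of the sets $A_i'$. Finally, if $(x,z)\in\Gamma$ and $h(b(x),z)\in D_i$, then $x\in A_i'$, and $d(z,z_i)\le\eps$ by \eqref{E:h}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:cover}]
Put $M_k=(n+1)m_k$. Choose $\eps=\eps_1>0$ such that $K$ has no finite closed cover of multiplicity at most $M_1$ by sets of diameter at most $4\eps$. Given $\eps_k$, apply Lemma~\ref{L:compress} to $M_{k+1}$ and $\eps_k$, and call the resulting numbers $\eps_{k+1}$ and $\delta_k$. We may decrease the $\delta_k$, so we assume that $\delta_k\to0$.

Suppose that $(A_v)_{v\in V}$ is a cover satisfying (i) and (ii), and put $\Gamma=\bigcup_vA_v\times\{v\}$. Take $L$ such that $\delta_L$ is smaller than the distance between any two distinct points of $V$. By (ii), the cover has multiplicity at most $m_L$, so $\Gamma$ is $(M_L,\eps_L)$-controlled. Applying Lemma~\ref{L:compress} for $k=L-1,\dots,1$, we find that $\Gamma$ is $(M_1,\eps)$-controlled, say by sets $A_i'$ and points $z_i$.

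By (i), for each $x\in K$ there is a $v\in\Gamma(x)$ with $d(x,v)\le\eps$. Hence the sets $A_i'\cap B(z_i,2\eps)$ cover $K$. They are closed, of multiplicity at most $M_1$, and of diameter at most $4\eps$. This contradicts the choice of $\eps$.
\end{proof}

\section{Compact convex sets}\label{S:compact}

We now come to the main result of the paper.

\begin{theorem}\label{T:compact}
Let $X$ be an r.i.\ quasi-Banach function space over $(\mathcal R,\mu)$. Assume that there are a regular function $\varphi$ and a number $a\in(0,\mu(\mathcal R))$ such that
\[
\int_0^1\frac{dt}{\varphi(t)}=\infty\qquad\text{and}\qquad\frac1\varphi\chi_{(0,a)}\in\overline X.
\]
Then $X$ contains a compact convex set that is neither an absolute retract nor Klee admissible. In particular, this holds for weak $L^1$ and for $L^p$, $0<p<1$.
\end{theorem}

The last sentence follows from the rest by taking $\varphi(t)=t$. For the proof we may assume that $a\le1$ and $\varphi(1)=1$. Fix $\Omega\subseteq\mathcal R$ with $\mu(\Omega)=a$, and equip it with the probability $\PP=\mu/a$. Let $Z$ be the real space $m_\varphi$ over $(\Omega,\PP)$, with the quasinorm
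\[
\norm f_\varphi=\sup_{0<t<1}\varphi(t)f^*(t).
\]
Here the rearrangement, like the norm $\norm\cdot_2$ below, is taken with respect to $\PP$. We have $\norm1_\varphi=1$, and $\norm{f+g}_\varphi\le2(\norm f_\varphi+\norm g_\varphi)$ because $(f+g)^*(t)\le f^*(t/2)+g^*(t/2)$. Consequently,
\begin{equation}\label{E:sum}
\norm{f_1+\dots+f_k}_\varphi\le\sum_{l=1}^k2^l\norm{f_l}_\varphi.
\end{equation}
Since $\varphi(2^{-s})\le(2/3)^s$ for integers $s\ge0$ and $f^*(t)\le t^{-1/2}\norm f_2$, we also have $\norm f_\varphi\le2\norm f_2$. Finally, put $c_j=2^{-j}/\varphi(2^{-j})$ for $j\ge0$. The assumptions on $\varphi$ give
\begin{equation}\label{E:c}
\tfrac34c_j\le c_{j+1}\le c_j\qquad\text{and}\qquad\sum_jc_j=\infty.
\end{equation}

The following lemma provides random variables $F(x)$ that are small in $Z$, although their averages over measures that are diffuse at the scale $\rho$ are close to the constant $1$. None of its bounds depends on $\rho$.

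\begin{lemma}\label{L:needle}
Let $J\ge1$, $\sigma=c_1+\dots+c_J$ and $\rho>0$, and let $\mathcal A$ be a finite algebra of measurable subsets of $\Omega$. Then there are a finite algebra $\mathcal A'\supseteq\mathcal A$ and a continuous map $F\colon K\to L^\infty(\mathcal A')$ with the following properties.
\begin{enumerate}
\item $\norm{(1-F(x))f}_2\le2^J\norm f_2$ for all $x\in K$ and $f\in L^\infty(\mathcal A)$.
\item For every positive measure $\nu$ on $K$ of mass at most $1$ there is a function $w\colon K\to[0,1]$ such that $w(x)=1$ whenever $\nu(B(x,\rho))\le2^{-J}$, and
\[
\norm{\nu(Fh)-\nu(wh)}_\varphi\le\frac{48}\sigma\sup_{x\in K}\norm{h(x)}_2\qquad\text{for all }h\colon K\to L^\infty(\mathcal A).
\]
\item $\norm{F(x)f}_\varphi\le100\,\sigma^{-1}\norm f_2$ for all $x\in K$ and $f\in L^\infty(\mathcal A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{L:partition} with $r=\rho/2$ and $\eta=1/\sigma$, and write $\alpha$ for the pair $(\tau,i)$. Then $\sum_\alpha u_\alpha=T$. As $\PP$ is non-atomic, there are $\{0,1\}$-valued random variables $\xi_{j,\alpha}$, $1\le j\le J$, independent of each other and of $\mathcal A$, with $\PP(\xi_{j,\alpha}=1)=2^{-j}/T$. Let $\mathcal A'$ be generated by $\mathcal A$ and these variables, and put
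\[
F(x)=\frac1\sigma\sum_{j,\alpha}c_j2^j\xi_{j,\alpha}u_\alpha(x).
\]
The variable $F(x)$ is independent of $\mathcal A$, has mean $1$, and has variance at most $\sigma^{-2}\sum_{j\le J}c_j^22^j\le2^J$. This proves (i).

For (ii), put $\nu_\alpha=\nu(u_\alpha)$, so that $\nu_\alpha\le1$ and $\sum_\alpha\nu_\alpha\le T$. Call the pair $(j,\alpha)$ \emph{light} if $2^j\nu_\alpha\le1$, and define
\[
w=\frac1{\sigma T}\sum_{(j,\alpha)\text{ light}}c_ju_\alpha.
\]
Then $0\le w\le1$. If $\nu(B(x,\rho))\le2^{-J}$ and $u_\alpha(x)>0$, then $\nu_\alpha\le2^{-J}$, so $(j,\alpha)$ is light for every $j$. Hence $w(x)=1$ for such $x$.

We may assume that $\norm{h(x)}_2\le1$ for all $x$. Put $h_\alpha=\nu(u_\alpha h)$. This variable is $\mathcal A$-measurable and $\norm{h_\alpha}_2\le\nu_\alpha$, so indices with $\nu_\alpha=0$ can be ignored from now on. We have to estimate
\[
Y=\sigma\bigl(\nu(Fh)-\nu(wh)\bigr)=\sum_{j,\alpha}c_j2^j\xi_{j,\alpha}h_\alpha-\frac1T\sum_{(j,\alpha)\text{ light}}c_jh_\alpha.
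\]
Fix an integer $s\ge0$. Call $(j,\alpha)$ \emph{heavy} if $2^j\nu_\alpha>2^s$, and \emph{medium} if it is neither light nor heavy. Then $Y=Y_1+Y_2+Y_3$, where
\[
Y_1=\sum_{\text{heavy}}c_j2^j\xi_{j,\alpha}h_\alpha,\qquad
Y_2=\sum_{\text{not heavy}}c_j\Bigl(2^j\xi_{j,\alpha}-\frac1T\Bigr)h_\alpha,\qquad
Y_3=\frac1T\sum_{\text{medium}}c_jh_\alpha.
\]
For the first term,
\[
\PP(Y_1\ne0)\le\frac1T\sum_{\text{heavy}}2^{-j}\le\frac1T\sum_\alpha2^{1-s}\nu_\alpha\le2^{1-s}.
\]

Let $j_\alpha$ be the largest integer with $2^{j_\alpha}\nu_\alpha\le2^s$, and note that $j_\alpha\ge s$. If $(j,\alpha)$ is not heavy, then $j=j_\alpha-l$ with $l\ge0$, and \eqref{E:c} gives
\[
c_j\le(4/3)^lc_s\qquad\text{and}\qquad2^j\nu_\alpha\le2^{s-l}.
\]
For medium pairs we moreover have $l<s$. The terms of $Y_2$ are orthogonal in $L^2$, so
\[
\norm{Y_2}_2^2\le\frac1T\sum_{\text{not heavy}}c_j^22^j\nu_\alpha^2\le\frac1T\sum_\alpha\nu_\alpha\,c_s^22^s\sum_{l\ge0}\Bigl(\frac89\Bigr)^l\le9c_s^22^s.
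\]
Further,
\[
\norm{Y_3}_2\le\frac1T\sum_\alpha\nu_\alpha\,c_s\sum_{0\le l<s}\Bigl(\frac43\Bigr)^l\le3c_s2^{s/2}.
\]
Thus $\norm{Y_2+Y_3}_2\le6c_s2^{s/2}$. Since $c_s2^s=1/\varphi(2^{-s})$, Chebyshev's inequality yields
\[
\PP\Bigl(\abs Y>\frac6{\varphi(2^{-s})}\Bigr)\le3\cdot2^{-s}.
\]
Given $t\in(0,1)$, choose $s$ with $t/8<2^{-s}\le t/4$. Then $Y^*(t)\le6/\varphi(2^{-s})$ and $\varphi(t)\le8\varphi(2^{-s})$. Hence $\norm Y_\varphi\le48$, which proves (ii).

For (iii), take $\nu=e_x$ and the constant map $h=f$. Light pairs now satisfy $u_\alpha(x)\le\frac12$, so $w(x)\le1/\sigma$ by Lemma~\ref{L:partition}(iii). Therefore
\[
\norm{F(x)f}_\varphi\le\frac2\sigma\bigl(48\norm f_2+\norm f_\varphi\bigr)\le\frac{100}\sigma\norm f_2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:compact}]
\emph{Step 1: the construction.} Put $\theta=1/64$. By \eqref{E:c}, we can choose integers $J_1<J_2<\dots$ such that the numbers $\sigma_k=c_1+\dots+c_{J_k}$ and $R_k=2^{J_1+\dots+J_k}$, with $R_0=1$, satisfy
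\begin{equation}\label{E:J}
100\,R_{k-1}/\sigma_k\le4^{-k}\theta\qquad\text{for }k\ge1.
\end{equation}
Only now do we apply Theorem~\ref{T:cover}, with $m_k=2^{J_k}$. It gives $\eps$ and $\delta_k$, and we put $\rho_k=\delta_k/4$.

Let $\mathcal A_0$ be the trivial algebra. Let $\mathcal A_k$ and $F_k$ be obtained from Lemma~\ref{L:needle} applied to $J_k$, $\rho_k$ and $\mathcal A_{k-1}$. Define
\[
H_0(x)=1,\qquad H_k(x)=\prod_{l=1}^k\bigl(1-F_l(x)\bigr).
\]
Each $H_k$ is a continuous map of $K$ into $L^\infty(\mathcal A_k)$, and $\norm{H_k(x)}_2\le R_k$ by Lemma~\ref{L:needle}(i). By Lemma~\ref{L:needle}(iii) and \eqref{E:J},
\[
\norm{H_k(x)-H_{k-1}(x)}_\varphi\le4^{-k}\theta.
\]
It follows from \eqref{E:sum} that $\norm{H_L(x)-H_k(x)}_\varphi\le4^{-k}\theta$ for $L>k$. So $H_k$ converges uniformly to a continuous map $H\colon K\to Z$, and
\begin{equation}\label{E:H1}
\norm{H(x)-1}_\varphi\le2\theta\qquad\text{for all }x\in K.
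\end{equation}

Let $\psi=(\psi_1,\dots,\psi_N)$ be a continuous partition of unity on $K$ whose supports have diameter at most $\eps$. Equip $Z\times\mathbb R^N$ with the quasinorm $\norm f_\varphi+\sum_i\abs{y_i}$. Put $\Phi=(H,\psi)$, and let $C$ be the closed convex hull of $\Phi(K)$.

\emph{Step 2: averages of $H$.} We claim that for every probability measure $\nu$ on $K$ and every $k\ge0$ there is a measure $\nu'$ with $0\le\nu'\le\nu$ such that
\begin{equation}\label{E:reduce}
\norm{\nu(H)-\nu'(H_k)}_\varphi\le4^{1-k}\theta
\end{equation}
and
\begin{equation}\label{E:heavy}
\nu(B(v,\rho_l))\ge2^{-J_l}\qquad\text{for every atom $v$ of $\nu'$ and every }l>k.
\end{equation}
Since $\nu$ has finite support, there is an $L>k$ such that $\norm{\nu(H)-\nu(H_L)}_\varphi\le4^{-k}\theta$ and every atom of $\nu$ has mass at least $2^{-J_L}$. Put $\nu_L=\nu$. For $l=L,\dots,k+1$, let $w_l$ be the function that Lemma~\ref{L:needle}(ii) assigns to $F_l$ and $\nu_l$, and put $\nu_{l-1}=(1-w_l)\nu_l$. Then
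\[
\norm{\nu_l(H_l)-\nu_{l-1}(H_{l-1})}_\varphi=\norm{\nu_l(F_lH_{l-1})-\nu_l(w_lH_{l-1})}_\varphi\le4^{-l}\theta.
\]
By \eqref{E:sum}, the measure $\nu'=\nu_k$ satisfies $\norm{\nu(H_L)-\nu'(H_k)}_\varphi\le4^{-k}\theta$, and \eqref{E:reduce} follows.

If $v$ is an atom of $\nu'$ and $k<l\le L$, then $w_l(v)<1$, whence $\nu(B(v,\rho_l))\ge\nu_l(B(v,\rho_l))>2^{-J_l}$. For $l>L$, \eqref{E:heavy} holds by the choice of $L$. This proves the claim.

\emph{Step 3: the set $C$ is compact.} For fixed $k$, the functions $\nu'(H_k)$ in \eqref{E:reduce} lie in the finite-dimensional space $L^\infty(\mathcal A_k)$ and have $L^2$ norm at most $R_k$. They therefore form a relatively compact subset of $Z$. Since $k$ is arbitrary, \eqref{E:reduce} shows that the convex hull of $H(K)$ is totally bounded. The same is then true of the convex hull of $\Phi(K)$, and $Z\times\mathbb R^N$ is complete.

\emph{Step 4: the set $C$ is neither an absolute retract nor Klee admissible.} Suppose otherwise, and let the finite set $V$ and the probability measures $\nu_x$ be given by Lemma~\ref{L:approx} for our $\theta$. For $v\in V$ put
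\[
A_v=\bigl\{x\in B(v,\eps);\ \nu_x(B(v,\rho_l))\ge2^{-J_l}\text{ for all }l\ge1\bigr\}.
\]
These sets are closed, because the masses of $\nu_x$ at the points of $V$ depend continuously on $x$.

We check that they cover $K$. Fix $x$, and let $\nu'$ be given by Step~2 for $\nu=\nu_x$ and $k=0$. Then $\nu'(H_0)$ is the constant $\nu'(K)$. By \eqref{E:H1}, \eqref{E:reduce} and the inequality $\norm{\nu_x(H)-H(x)}_\varphi\le\theta$,
\[
\abs{1-\nu'(K)}\le4(2\theta+4\theta+\theta)<\tfrac12.
\]
On the other hand, every $\psi_i$ with $\psi_i(x)>0$ vanishes outside $B(x,\eps)$, so
\[
\nu_x(B(x,\eps))\ge\sum_{i:\ \psi_i(x)>0}\nu_x(\psi_i)\ge1-\theta.
\]
Since $\nu'\le\nu_x$, the measure $\nu'$ has an atom $v\in B(x,\eps)$. By \eqref{E:heavy}, $x\in A_v$.

Next fix $x$ and $l$. In the set $\{v;\ x\in A_v\}$ choose a maximal subset whose points are at mutual distance greater than $2\rho_l$. The balls of radius $\rho_l$ about these points are disjoint, and each has $\nu_x$-measure at least $2^{-J_l}$. So there are at most $m_l$ such points. By maximality, the balls of radius $2\rho_l$ about them cover $\{v;\ x\in A_v\}$. This set is thus $(m_l,\delta_l)$-small, which contradicts Theorem~\ref{T:cover}.

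\emph{Step 5: transfer to $X$.} Extend each $f\in Z$ by zero. Its rearrangement with respect to $\mu$ vanishes on $[a,\infty)$, and at $t\in(0,a)$ it is at most $\norm f_\varphi/\varphi(t/a)\le\norm f_\varphi/\varphi(t)$. By Theorem~\ref{T:rep},
\[
\norm f_X\le\norm{\chi_{(0,a)}/\varphi}_{\overline X}\,\norm f_\varphi.
\]
Choose disjoint sets $E_1,\dots,E_N\subseteq\mathcal R\setminus\Omega$ of finite positive measure. The linear map $(f,y)\mapsto f+\sum_iy_i\chi_{E_i}$ from $Z\times\mathbb R^N$ to $X$ is continuous and injective. It therefore maps the compact set $C$ affinely and homeomorphically onto its image, and this image is the required set.
\end{proof}

A continuous injection is a homeomorphism on every compact set. So the set constructed in weak $L^1$ over $(0,1)$ serves at the same time in all the spaces $L^p(0,1)$, $0<p<1$, and in the space $L^0(0,1)$ with the topology of convergence in measure.

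\begin{corollary}\label{C:keller}
For $0<p<1$, the space $L^p(0,1)$ contains an infinite-dimensional compact convex set that is not homeomorphic to the Hilbert cube and is not a retract of $L^p(0,1)$.
\end{corollary}

\begin{proof}
Finite-dimensional convex sets and the Hilbert cube are absolute retracts. So is $L^p(0,1)$, because the Mazur map $f\mapsto\abs f^{p-1}f$ is a homeomorphism onto $L^1(0,1)$. Hence the set from Theorem~\ref{T:compact} has all the stated properties.
\end{proof}

\subsection{The role of local integrability}
We now show that Theorem~\ref{T:compact} is sharp in two scales of spaces. The positive direction is a direct consequence of Dugundji's theorem.

\begin{proposition}\label{P:P5}
If a quasi-Banach function space $X$ satisfies \textup{(P5)}, then every non-empty compact convex subset of $X$ is an absolute retract.
\end{proposition}

\begin{proof}
Write $\mathcal R$ as a countable union of sets $E_k$ of finite measure. The seminorms $\int_{E_k}\abs f\,d\mu$ are continuous on $X$ and define a metrisable locally convex topology. On a compact set, this topology coincides with the original one.
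\end{proof}

Together with Theorems~\ref{T:marc} and~\ref{T:compact}, this adds a topological condition to the characterisation of (P5) in \cite{MNPT}.

\begin{corollary}\label{C:marc}
For a regular function $\varphi$ the following statements are equivalent:
\begin{enumerate}
\item every non-empty compact convex subset of $m_\varphi$ is an absolute retract,
\item $m_\varphi$ satisfies \textup{(P5)},
\item $\int_0^1dt/\varphi(t)<\infty$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{C:lorentz}
Let $p\in(0,\infty)$ and $q\in(0,\infty]$. Every non-empty compact convex subset of the Lorentz space $L^{p,q}$ over $(\mathcal R,\mu)$ is an absolute retract if and only if either $p>1$, or $p=1$ and $q\le1$.
\end{corollary}

\begin{proof}
In the listed cases $L^{p,q}$ satisfies (P5), and Proposition~\ref{P:P5} applies. In all other cases the restriction of $1/(t\log_2(8/t))$ to a small interval $(0,a)$ belongs to $L^{p,q}$, and we use Theorem~\ref{T:compact} with the second function of Example~\ref{E:phi}.
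\end{proof}

We do not claim that the failure of (P5) is sufficient for every r.i.\ space. Some regularity should be expected to matter, since Kalton \cite{Kal} found Orlicz function spaces with trivial dual in which every compact convex set is locally convex.

\section{Closed subspaces of \texorpdfstring{$\ell^p$}{lp}}\label{S:linear}

The coordinate functionals separate the points of $\ell^p$, so all its non-empty compact convex subsets are absolute retracts. For linear subspaces the situation is different. In this section the scalars may be real or complex.

\begin{theorem}\label{T:linear}
For every $p\in(0,1)$, the space $\ell^p$ has a closed linear subspace that is neither an absolute retract nor Klee admissible.
\end{theorem}

The approximating measures are no longer positive, so we will measure their concentration by Lipschitz test functions instead of balls.

\begin{proof}
\emph{Step 1: the construction.} Put $\Lambda_k=4^{k/p}$ and $\eta_1=\frac14$. Define positive integers $m_k$ and numbers $\eta_k$ inductively so that
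\[
\Lambda_k\,m_k^{1-1/p}\le\frac{\eta_k}2\qquad\text{and}\qquad\eta_{k+1}=\frac{\eta_k}{2m_k}.
\]
Apply Theorem~\ref{T:cover} to the shifted sequence $(m_{k+1})_{k\ge1}$ to obtain $\eps$ and $(\delta_k)_{k\ge1}$. Put $\rho_0=\eps$, $\rho_k=\delta_k/4$ for $k\ge1$, and $\kappa_k=\sum_{l=0}^k2/\rho_l$.

Let $L_1=\kappa_1$. Given $L_k$, apply Lemma~\ref{L:partition} with $\eta=1$ and radius
\[
r_k=\frac{\eta_{k+1}}{2\Lambda_{k+1}L_k}.
\]
This gives $T_k$, points $z_i^k$ and functions $u^k_{\tau,i}$. Put
\[
L_{k+1}=\max\Bigl\{\kappa_{k+1},\ L_k+\sum_{\tau,i}\Lip u^k_{\tau,i}\Bigr\}.
\]
Now define
\[
\Phi(x)=\bigl((4^kT_k)^{-1/p}\,u^k_{\tau,i}(x)\bigr)_{k,\tau,i}.
\]
By Lemma~\ref{L:partition}, $\sum_{\tau,i}u^k_{\tau,i}(x)^p\le2T_k$. Hence $\Phi\colon K\to\ell^p$ is a uniform limit of continuous maps, and $\norm{\Phi(x)}_p^p\le\sum_{k\ge1}2\cdot4^{-k}=\frac23$. Let $E$ be the closed linear span of $\Phi(K)$.

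\emph{Step 2: concentration of measures.} Let $\mathcal F_k$ be the set of real functions $f$ on $K$ with $\abs f\le1$ and $\Lip f\le L_k$. Let $\nu$ be a scalar measure with $\norm{\nu(\Phi)}_p\le1$. We claim that for each $k\ge1$ there is a non-empty set $S_k\subseteq K$ of at most $m_k$ points such that
\begin{equation}\label{E:conc}
\abs{\nu(f)}\le\eta_k\qquad\text{for every }f\in\mathcal F_k\text{ that vanishes on }S_k.
\end{equation}

For each $l$ we have $\sum_{\tau,i}\abs{\nu(u^l_{\tau,i})}^p\le4^lT_l$. So there is an index $\tau_l$ such that the numbers $a_i^l=\nu(u^l_{\tau_l,i})$ satisfy
\[
\sum_i\abs{a_i^l}\le\Bigl(\sum_i\abs{a_i^l}^p\Bigr)^{1/p}\le\Lambda_l.
\]
Given $f\in\mathcal F_k$, put $f^{(k)}=f$ and
\[
f^{(l+1)}=f^{(l)}-\sum_if^{(l)}(z_i^l)\,u^l_{\tau_l,i}\qquad\text{for }l\ge k.
\]
By induction, $\abs{f^{(l+1)}}\le r_lL_l=\eta_{l+1}/(2\Lambda_{l+1})$ and $f^{(l+1)}\in\mathcal F_{l+1}$. In particular $\nu(f^{(l)})\to0$, so $\nu(f)=\sum_{l\ge k}\sum_if^{(l)}(z_i^l)a_i^l$. Therefore
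\begin{equation}\label{E:tele}
\Bigl\lvert\nu(f)-\sum_if(z_i^k)a_i^k\Bigr\rvert\le\sum_{l>k}\frac{\eta_l}2\le\frac{\eta_k}2.
\end{equation}
Let $S_k$ consist of the points $z_i^k$ that correspond to the $m_k$ largest values of $\abs{a_i^k}$, or of all these points if there are fewer. Each remaining value is at most $\Lambda_km_k^{-1/p}$, so their sum is at most $\Lambda_km_k^{1-1/p}\le\eta_k/2$. This proves \eqref{E:conc}. By homogeneity, \eqref{E:tele} also shows that every scalar measure $\nu$ satisfies
\begin{equation}\label{E:first}
\abs{\nu(f)}\le(\Lambda_1+1)\norm{\nu(\Phi)}_p\qquad\text{for }f\in\mathcal F_1.
\end{equation}

\emph{Step 3: a family of closed sets.} Suppose that $E$ is an absolute retract or is Klee admissible. Choose $\theta>0$ with $\theta^p\le\frac13$ and $(\Lambda_1+1)\theta\le\frac12$, and let $V$ and $\nu_x$ be given by Lemma~\ref{L:approx}. Then $\norm{\nu_x(\Phi)}_p\le1$, so Step~2 provides sets $S_k(x)$ for each $\nu_x$.

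For $v\in V$, let $\mathcal F_k(v)$ be the set of real functions $f$ that vanish outside $B(v,2\rho_k)$ and satisfy $\abs f\le1$ and $\Lip f\le\kappa_k$. Put
\[
A_v=\Bigl\{x\in B(v,\eps);\ \sup_{f\in\mathcal F_k(v)}\abs{\nu_x(f)}\ge2\eta_{k+1}\text{ for all }k\ge1\Bigr\}.
\]
Each supremum is a continuous function of $x$, so $A_v$ is closed.

If $x\in A_v$, then some $f\in\mathcal F_k(v)\subseteq\mathcal F_{k+1}$ satisfies $\abs{\nu_x(f)}>\eta_{k+1}$. By \eqref{E:conc}, the ball $B(v,2\rho_k)$ meets $S_{k+1}(x)$. Hence $\{v;\ x\in A_v\}$ is $(m_{k+1},\delta_k)$-small for every $k$. To contradict Theorem~\ref{T:cover}, it remains to show that the sets $A_v$ cover $K$.

\emph{Step 4: the sets $A_v$ cover $K$.} Fix $x\in K$. We construct functions $f_k\colon K\to[0,1]$, $k\ge0$, such that
\[
\Lip f_k\le\kappa_k\qquad\text{and}\qquad\abs{\nu_x(f_k)}\ge2\eta_{k+1},
\]
such that $f_k$ vanishes outside a ball of radius $\rho_k$, and such that $f_0\ge f_1\ge\dots$. The function $f_0=(1-d(\cdot,x)/\eps)^+$ is suitable, by \eqref{E:first} applied to $\nu_x-e_x$.

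Given $f_{k-1}$, list the points of $S_k(x)$ as $s_1,\dots,s_m$, where $m\le m_k$. Put
\[
g_0=0,\qquad g_j=\max_{i\le j}\bigl(1-d(\cdot,s_i)/\rho_k\bigr)^+.
\]
Then
\[
f_{k-1}=f_{k-1}(1-g_m)+\sum_{j=1}^mf_{k-1}(g_j-g_{j-1}).
\]
Each summand lies between $0$ and $f_{k-1}$ and has Lipschitz constant at most $\kappa_{k-1}+2/\rho_k=\kappa_k$. The first one vanishes on $S_k(x)$, so by \eqref{E:conc} its integral has modulus at most $\eta_k$. Thus for some $j$ the function $f_k=f_{k-1}(g_j-g_{j-1})$ satisfies $\abs{\nu_x(f_k)}\ge\eta_k/m_k=2\eta_{k+1}$. It vanishes outside $B(s_j,\rho_k)$, which completes the induction.

The finite sets $\{v\in V;\ f_k(v)>0\}$ are non-empty and decrease with $k$, so they have a common point $v$. Then $d(x,v)\le\eps$, and $f_k\in\mathcal F_k(v)$ for every $k\ge1$. Hence $x\in A_v$, as required.
\end{proof}

We finish with the consequences announced in the Introduction.

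\begin{corollary}
Let $0<p<1$, and let $E$ be the subspace from Theorem~\ref{T:linear}.
\begin{enumerate}
\item $E$ is a separable infinite-dimensional quasi-Banach space with a separating dual that is not homeomorphic to any Banach space.
\item There is no continuous retraction of $\ell^p$ onto $E$.
\item There is a bounded linear surjection $\ell^p\to E$, and no such surjection has a continuous right inverse.
\end{enumerate}
\end{corollary}

\begin{proof}
Banach spaces are absolute retracts, and so is $\ell^p$, which is homeomorphic to $\ell^1$ by the Mazur map. This gives (i) and (ii). Every separable $p$-normed complete space is a quotient of $\ell^p$, see \cite{KPR}. A continuous right inverse of a surjection $\ell^p\to E$ would make $E$ homeomorphic to a retract of $\ell^p$, which proves (iii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCZ} T.~Banakh, R.~Cauty, and M.~Zarichnyi. Open problems in infinite-dimensional topology. In \emph{Open Problems in Topology II}. Elsevier, 2007.

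\bibitem{BP} C.~Bessaga and A.~Pe\l czy\'nski. \emph{Selected Topics in Infinite-Dimensional Topology}. PWN, Warsaw, 1975.

\bibitem{Cau} R.~Cauty. Un espace m\'etrique lin\'eaire qui n'est pas un r\'etracte absolu. \emph{Fund. Math.}, 146:85--99, 1994.

\bibitem{DK} T.~Dobrowolski and N.~J. Kalton. Cauty's space enhanced. \emph{Topology Appl.}, 159, 2012.

\bibitem{DT} T.~Dobrowolski and H.~Toru\'nczyk. Separable complete ANR's admitting a group structure are Hilbert manifolds. \emph{Topology Appl.}, 12:229--235, 1981.

\bibitem{Dra} A.~N. Dranishnikov. On a problem of P.~S. Aleksandrov. \emph{Mat. Sb.}, 135:551--557, 1988.

\bibitem{Dug} J.~Dugundji. An extension of Tietze's theorem. \emph{Pacific J. Math.}, 1:353--367, 1951.

\bibitem{DW} J.~Dydak and J.~J. Walsh. Infinite-dimensional compacta having cohomological dimension two: an application of the Sullivan conjecture. \emph{Topology}, 32:93--104, 1993.

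\bibitem{Eng} R.~Engelking. \emph{Theory of Dimensions, Finite and Infinite}. Heldermann, Lemgo, 1995.

\bibitem{Kad} M.~I. Kadec. Proof of the topological equivalence of all separable infinite-dimensional Banach spaces. \emph{Funct. Anal. Appl.}, 1:53--62, 1967.

\bibitem{Kal} N.~J. Kalton. An $F$-space with trivial dual where the Krein--Milman theorem holds. \emph{Israel J. Math.}, 36:41--50, 1980.

\bibitem{KPR} N.~J. Kalton, N.~T. Peck, and J.~W. Roberts. \emph{An $F$-space Sampler}. Cambridge University Press, 1984.

\bibitem{Kel} O.-H. Keller. Die Homoiomorphie der kompakten konvexen Mengen im Hilbertschen Raum. \emph{Math. Ann.}, 105:748--758, 1931.

\bibitem{Klee} V.~Klee. Leray--Schauder theory without local convexity. \emph{Math. Ann.}, 141:286--296, 1960.

\bibitem{Lac} R.~C. Lacher. Cell-like mappings and their generalizations. \emph{Bull. Amer. Math. Soc.}, 83:495--552, 1977.

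\bibitem{LeeNaor} J.~R. Lee and A.~Naor. Extending Lipschitz functions via random metric partitions. \emph{Invent. Math.}, 160:59--95, 2005.

\bibitem{LN} E.~Lorist and Z.~Nieraeth. Banach function spaces done right. \emph{Indag. Math.}, 35:247--268, 2024.

\bibitem{MNPT} A.~Musilov\'a, A.~Nekvinda, D.~Pe\v sa, and H.~Tur\v cinov\'a. On the properties of rearrangement-invariant quasi-Banach function spaces. arXiv preprint, April 2024.

\bibitem{NP} A.~Nekvinda and D.~Pe\v sa. On the properties of quasi-Banach function spaces. \emph{J. Geom. Anal.}, 34, 2024.

\bibitem{NSA} Nguyen To Nhu, J.~M.~R. Sanjurjo, and Tran Van An. The AR-property for Roberts' example of a compact convex set with no extreme points, Parts 1 and 2. \emph{Proc. Amer. Math. Soc.}, 125, 1997.

\bibitem{NT} Nguyen To Nhu and Le Hoang Tri. Every needle point space contains a compact convex AR-set with no extreme points. \emph{Proc. Amer. Math. Soc.}, 120:1261--1265, 1994.

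\bibitem{Rob} J.~W. Roberts. A compact convex set with no extreme points. \emph{Studia Math.}, 60:255--266, 1977.

\bibitem{Wal} J.~J. Walsh. Dimension, cohomological dimension, and cell-like mappings. In \emph{Shape Theory and Geometric Topology}, Lecture Notes in Math. 870, pages 105--118. Springer, 1981.

\bibitem{West} J.~E. West. Open problems in infinite dimensional topology. In \emph{Open Problems in Topology}, pages 523--597. North-Holland, 1990.

\end{thebibliography}

\end{document}
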